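\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Nm}{\mathrm N}
\newcommand{\e}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Infinitely many exceptional primes for modular forms of fixed level.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for infinitely many primes $\ell$ some eigenform of level $1$ has a mod $\ell$ representation of type $S_4$, and that for infinitely many $\ell$ some eigenform of level $4$ has one of type $A_5$. We also obtain infinitely many octahedral newforms of weight $1$ and prime level, and infinitely many $S_5$-extensions of $\Q$ ramified at a single finite prime.
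\end{abstract}
\maketitle

\section{Introduction.}

A modular mod $\ell$ Galois representation is called exceptional if its projective image is $A_4$, $S_4$ or $A_5$. The best known example, found by Swinnerton--Dyer \cite{sd} and established by Haberland \cite{hab}, belongs to the cusp form of level $1$ and weight $16$, with $\ell=59$. Kiming and Verrill \cite{kv} showed how to read off the level and weight of an exceptional representation from the field that it cuts out projectively. In their account the prime $59$ is explained by a quartic field of discriminant $-59^3$.

This leaves open whether such congruences are sporadic. If the level is fixed and the weight varies, do infinitely many primes $\ell$ occur? In level $1$ one needs infinitely many fields with a given non-abelian Galois group, each ramified at only one finite prime. Examples and heuristics suggest that they exist, cf.\ \cite{dou}, \cite{jr}, but we have not found a proof in the literature for any non-abelian group. The situation is the same for exotic newforms of weight $1$ and prime level, which were classified by Serre \cite{ser}. The known estimates for their number, \cite{duk}, \cite{mv}, \cite{bg}, are upper bounds.

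We answer the question affirmatively for $S_4$ in level $1$ and for $A_5$ in level $4$. The fields come from three explicit families of polynomials, arranged so that the only varying ramified prime is a value of $F(x,y^2)$ or $F(x,y^3)$, with $F$ a binary quadratic form. For $A_5$, and also for $S_5$, the first shape suffices, and we can quote Xiao's extension \cite{xia} of the theorem of Friedlander and Iwaniec \cite{fi}. Primes of that kind were used for a different problem on modular forms in \cite{djr}.

For $S_4$ we need primes $256y^6\mp27x^2$, and most of the paper is devoted to finding them. Primes $x^2+y^6$ were obtained in \cite{fi2} assuming the existence of exceptional characters, and primes $ax^2+by^3$ in \cite{mer2} assuming a conjecture on Hecke eigenvalues. The unconditional results \cite{hbl}, \cite{mer1}, \cite{gmpp} concern denser sequences. We follow \cite{fi} in reducing the bilinear sums to a congruence modulo a determinant, and we use the comparison sieve of \cite{hb1}. For sixth powers the range given by the method of \cite{fi} is empty. To get past this we give $y$ many prime factors. Some of them are kept outside Cauchy's inequality, a device familiar from \cite{bfi}, and two of these are then used to dilate the residue class in the congruence.

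Sections \ref{res} and \ref{exam} contain the results and some examples. The fields are constructed in section \ref{fields}. The bilinear estimate is proved in section \ref{det}, and the sieve is carried out in section \ref{main}.
\medskip

\noindent{\bf Notation.} For each prime $\ell$ we fix a prime $\lambda$ of $\overline\Q$ above it. The projective kernel field of a representation is the field cut out by its projectivisation. We write $I_p$ for an inertia group at $p$. Throughout, $X$ is large, $L=\log X$, $\e>0$ is arbitrarily small, and $e(t)=e^{2\pi it}$. In a congruence, $\bar a$ is the inverse of $a$.

\section{Statement of results.}\label{res}

\begin{thm}\label{t1}
There is a constant $C$ such that, for large $X$, each of the classes $3$ and $5$ modulo $8$ contains at least $X^{2/3}L^{-C}$ primes $\ell\le X$ with the following properties.

(a) There is a non-real $S_4$-extension $K/\Q$ unramified outside $\ell\cdot\infty$.

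(b) The field $K$ is the projective kernel field of the mod $\lambda$ representation of a cuspidal eigenform on $\SL_2(\Z)$ in each of the weights
$$
\frac{\ell+5}4,\ \frac{3\ell+7}4\quad\mbox{if }\ell\equiv3\pod 8,\qquad
\frac{\ell+3}4,\ \frac{3\ell+1}4\quad\mbox{if }\ell\equiv5\pod 8 .
$$

(c) If $\ell\equiv5\pod8$, there is an octahedral newform of weight $1$ and level $\ell$.
\end{thm}

\begin{thm}\label{t2}
For infinitely many primes $\ell\equiv1\pod5$ there is a cuspidal eigenform of weight $(\ell+4)/5$ on $\Gamma_1(4)$ whose mod $\lambda$ representation is of type $A_5$, and there is an icosahedral newform of weight $1$ and level $4\ell$.
\end{thm}

\begin{thm}\label{t3}
For infinitely many primes $\ell$ there is a quintic field of discriminant $-\ell^3$ whose Galois closure has group $S_5\cong\PGL_2(\F_5)$.
\end{thm}

\noindent{\bf Remarks:} (1) Weights in level $1$ are even. The list of weights in \cite{kv} therefore shows that a prime which is exceptional for a form of level $1$ and weight $k$ satisfies $\ell\le4k-3$. By Theorem \ref{t1}, equality holds infinitely often.

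\noindent(2) The proof of Theorem \ref{t1} uses Siegel's theorem, so it gives no effective value for how large $X$ must be.

\section{Examples.}\label{exam}

The fields of Theorem \ref{t1} are the splitting fields of $T^4+\ell T+3\ell y^2$ with $\ell=256y^6\mp27x^2$. The choice $x=y=1$ gives $\ell=229$ and $\ell=283$. Thus $229$ is exceptional in level $1$ and weights $58$, $172$, while $283$ is exceptional in weights $72$, $214$. Each prime with the lower sign has the same local behavior as $59$ has in the classical example.

An instance of Theorem \ref{t3} is $\ell=5791$, with the field defined by $T^3(T+25)^2-4\ell(T-2)$.

\section{Three families of number fields.}\label{fields}

We shall use the following observation. Let $p$ be odd, and suppose that the discriminant of a polynomial has even valuation at $p$. Then $I_p$ acts on the roots by even permutations. Hence it acts trivially as soon as it fixes all but two of them.

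\begin{lem}\label{s4}
Suppose that $\ell=256y^6\mp27x^2$ is a prime with $\ell>12y^2+1$. Then the splitting field $K$ of $f=T^4+\ell T+3\ell y^2$ is a non-real $S_4$-extension unramified outside $\ell\cdot\infty$. For the upper sign, $\ell\equiv5\pod8$ and $K$ is locally totally ramified and cyclic of degree $4$ at $\ell$. For the lower sign, $\ell\equiv3\pod8$ and $K$ is locally dihedral of degree $8$ at $\ell$.
\end{lem}

\begin{proof}
As $\ell$ is prime, $x$ is odd and $\gcd(3x,y)=1$. The discriminant of $f$ is $\pm3^6x^2\ell^3$. The polynomial is Eisenstein at $\ell$, which gives the local statements.

If $p>3$ divides $x$, the identity $4f-Tf'=3\ell(T+4y^2)$ shows that $-4y^2$ is the only repeated root modulo $p$. It is a double root since $f''=12T^2$. So $p$ is unramified. At $3$, put $c=x/16y^3$. Then
$$
f\bigl(4y^2(3U-1)\bigr)=2^83^3y^8\bigl(3U^4-4U^3+2U^2\mp c^2(12U-1)\bigr).
$$
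One root of this lies in $\Q_3\setminus\Z_3$. The others reduce to the roots of $U^3+U^2\mp c^2$, which is not a cube. So $3$ is unramified as well.

An integer root of the resolvent cubic $U^3-12\ell y^2U-\ell^2$ would be $\ell$ or $-\ell$, and would force $|\ell-12y^2|=1$. Hence the Galois group contains an element of order $3$ as well as a $4$-cycle, and is $S_4$. The squares of the roots of $f$ have sum $0$, so $K$ is not real.
\end{proof}

For the other two families we use \cite{xia}, Theorem 1.1. It implies that $F(a,y^2)$ takes infinitely many positive prime values whenever $F$ is a primitive irreducible integral binary quadratic form with $F(T,1)\not\equiv T(T+1)\pmod2$.

\begin{proof}[Proof of Theorem \ref{t2}]
The form $(120a+81b)^2-2^{10}5^5b^2$ satisfies these hypotheses. So there are infinitely many primes
$$
\ell=x^2-2^{10}5^5y^4>5,\qquad x=120a+81y^2 .
$$
Here $\gcd(y,30x)=1$, $x\equiv1\pod8$, $3\mid x$, $5\nmid x$ and $\ell\equiv1\pod{15}$. Let $K$ be the splitting field of
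$$
f=T^5+4\ell T+128\ell y ,
$$
which has discriminant $2^{18}\ell^4x^2$. As before, $K$ is not real. At $\ell$ it is totally ramified and cyclic of degree $5$. Modulo a prime $p\mid x$ the only repeated root of $f$ is $-40y$, and it is double, so $p$ is unramified. Modulo $3$, up to a change of sign of $T$ and $f$, we have $f\equiv(T+1)^2(T^3+T^2-1)$, and the cubic is irreducible. Hence the Galois group is $A_5$.

Choose $\xi\in\Z_2$ with $\xi^2=x$. A constant multiple of $f((1+i)\xi U)$ is congruent to $U^5-U$ modulo $32/(1+i)$. By Hensel's lemma $f$ splits over $\Q_2(i)$, with four roots of valuation $1/2$. So the completion of $K$ above $2$ is $\Q_2(i)$.

Embed $A_5$ in $\PGL_2(\mathbb C)$. By Tate's theorem (\cite{ser}, \S6) there is a linear lift $r$, unramified outside $2\ell\cdot\infty$, with $r|_{I_2}\cong\chi_{-4}\oplus1$ and $r|_{I_\ell}\cong\alpha\oplus1$, where $\alpha$ has order $5$. It is odd of conductor $4\ell$, and so it comes from a newform of weight $1$ by \cite{kw}. After replacing $r$ by a Galois conjugate, $\alpha$ reduces mod $\lambda$ to the power $(\ell-1)/5$ of the cyclotomic character. The reduction of $r$ then has Serre level $4$ and Serre weight $(\ell+4)/5$, and \cite{kw} gives the required eigenform.
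\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
There are infinitely many primes $\ell=576a^2-60ay^2+5275y^4$. With $x=96a-5y^2$ we have $16\ell=x^2+3^35^5y^4$. Moreover $\gcd(y,6)=\gcd(x,30y)=1$ and $\ell\equiv7\pod{12}$. Put
$$
f=T^3(T+25y)^2-4\ell(T-2y),\qquad g=2T^2+20yT-75y^2 .
$$
Then $4f=g^2\cdot(T+30y)-x^2(T-2y)$, and $f$ has discriminant $-2^{10}\ell^3x^4$.

Let $p\mid x$. The discriminant $1000y^2$ of $g$ and the values $g(-30y)=1125y^2$, $g(2y)=-27y^2$ are $p$-adic units. For either root $T_0$ of $g$, the polynomial $4x^{-2}f(T_0+xU)$ therefore reduces to the separable quadratic
$$
g'(T_0)^2(T_0+30y)U^2-(T_0-2y).
$$
So $f$ splits over the maximal unramified extension of $\Q_p$.

At $2$ we have $f(2U)/8\equiv U^3+U+1$, so $f$ has an unramified cubic factor. The remaining quadratic factor has discriminant $-\ell\equiv1\pod4$ up to a square, and is unramified too.

At $\ell$, both $f(0)$ and $f(-25y)$ have valuation $1$. So $I_\ell$ acts through a permutation of cycle type $(3,2)$. Finally, $f\equiv(T+y)(T^4+yT^3-1)\pmod3$, and the quartic is irreducible. The Galois group is thus transitive and contains a transposition, so it is $S_5$. The quintic field has discriminant $-\ell^3$.
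\end{proof}

\section{A determinant equation.}\label{det}

\subsection{Statement.}
Fix $0<\delta<1/100$ and an integer $J$, large in terms of $\delta$. Implied constants may depend on $\delta$, $J$, $\e$ and on exponents called $B$. Define
$$
\sigma=\frac1{6((J+1)^2-2^{-J})},\qquad P=X^\sigma,\qquad E=P^{2^{-J}} .
$$
Let $\sigma_i=\sigma(1+2^{-i})$ for $1\le i\le J$, and $\sigma_i=\sigma$ for $J<i\le J^2+2J$. Then $\sum\sigma_i=1/6$. Fix one of the two signs, and let $\cP_i$ be the set of primes $p\equiv1\pod3$ with
$$
4^{\pm i}X^{\sigma_i}<p\le2\cdot4^{\pm i}X^{\sigma_i}.
$$
These sets are disjoint. A {\it product set} consists of all $\prod_{i\in I}p_i$ with $p_i\in\mathcal Q_i$, for some set of indices $I$ and some $\mathcal Q_i\subset\cP_i$. Let $\cY$ be the full product set, formed with all the $\cP_i$.

The $\sigma_i$ are chosen so that their subsums have spacing $\sigma2^{-J}$, which is far smaller than any single $\sigma_i$. All losses below will be powers of $E$ with exponent polynomial in $J$, hence at most a small power of $P$.

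For $v,w\in\Z^2$ write $[v,w]$ for their determinant. Call a function $\beta$ supported on $|v|^2\le N$ {\it balanced} if, for every $B$,
$$
\sum_{v\in\mathcal K,\ v\equiv v_0\ (q)}\beta(v)\ll NL^{-B}
$$
uniformly for convex sets $\mathcal K$, moduli $q\le L^B$ and $v_0\in\Z^2$.

\begin{prop}\label{p1}
Let $MN\asymp X$ and $X^{1/3+\delta}\ll N\ll X^{1/2-\delta}$. Let $\alpha$, $\beta$ be bounded functions supported on primitive vectors with $|w|^2\le M$ and $|v|^2\le N$ respectively. If $\beta$ is balanced, then for every $B$
$$
\sum_{y\in\cY}\ \sum_{[v,w]=y^3}\beta(v)\alpha(w)\ll X^{2/3}L^{-B}.
$$
\end{prop}

The proof has three parts. In section \ref{first} we remove $\alpha$ and arrive at a sum over pairs $v_1,v_2$, weighted by a function of a residue class. In section \ref{dil} we bound such sums for two kinds of weights. In section \ref{end} we expand our weight in Dirichlet characters. Only characters of small conductor escape section \ref{dil}, and for these we use that $\beta$ is balanced.

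\subsection{Three lemmas.}
If $v$ is primitive and $D=[v,w]\ne0$, there is a unique class $\rho$ modulo $D$ with $w\equiv\rho v\pmod D$. We write $\rho=w/v$. Moving $v$ to $(1,0)$ shows that $D$ and $\rho$ determine the $\SL_2(\Z)$-orbit of the pair. The class is a unit exactly when $w$ is primitive.

A {\it $q$-lattice} is a lattice $\Z v+q\Z^2=\{w: q\mid[v,w]\}$ with $v$ primitive. Each primitive vector lies in exactly one $q$-lattice. We recall that a plane lattice of covolume $\kappa$ has $O(1+t^2/\kappa)$ primitive vectors of length at most $t$.

\begin{lem}\label{orb}
An orbit of determinant $D\neq0$ contains $O(R_1R_2/|D|)$ pairs with $|v|\le R_1$, $|w|\le R_2$. So there are $O(R_1R_2)$ such pairs with $v$ primitive and $[v,w]=D$.
\end{lem}

\begin{proof}
The rows of the matrix with columns $v/R_1$, $w/R_2$ have bounded length. They form a basis of a fixed lattice of covolume $\kappa=|D|/R_1R_2$. The first row has some length $t\gg\kappa$, and it can be completed in $O(1/t)$ ways. Summing $(1+t^2/\kappa)/t$ over dyadic $t$ gives $O(1/\kappa)$.
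\end{proof}

Put $A=3\lceil2/\sigma\rceil$, so that $A$ has order $J^2$.

\begin{lem}\label{chars}
Let $\mathcal Q\subset\cP_i$ and $E\le Z\le P^{1/2}$. There are $O(Z^A)$ primitive characters $\psi$ of conductor at most $X$ with $|\sum_{p\in\mathcal Q}\psi(p)|>X^{\sigma_i}/Z$. For each $q\le X$ there are $O(Z^A)$ characters $\chi$ modulo $q$ with $|\sum_{p\in\mathcal Q}\chi^3(p)|>X^{\sigma_i}/Z$.
\end{lem}

\begin{proof}
The power $A/3$ of the sum has bounded coefficients and length $\gg X^2$. The large sieve applied to it bounds the first number by $O(Z^{2A/3})$. Passing from $\chi^3$ to its primitive character changes the sum by $O(1)$, and a character modulo $q$ has $O(X^\e)$ cube roots. This gives the second bound.
\end{proof}

\begin{lem}\label{peel}
Let $\cY_0$ be a product set with elements $y_0\asymp Y_0$, where $N\ge Y_0^3P^{100}$. If $\beta_1,\beta_2$ are bounded and supported on primitive vectors with $|v|^2\le N$, then
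$$
\sum_{v_1,v_2}\beta_1(v_1)\beta_2(v_2)\Bigl(\sum_{y_0\in\cY_0,\ y_0^3\mid[v_1,v_2]}y_0^3-|\cY_0|\Bigr)\ll Y_0N^2P^{-1/2}.
$$
\end{lem}

\begin{proof}
We remove the prime variables one at a time. Let $q$ be the cube of the product of the variables preceding $p\in\mathcal Q_i$. Put $P_i=X^{\sigma_i}$, $\nu=N/q$ and $k_p(v_1,v)=p^31_{p^3\mid[v_1,v]}-1$. It suffices to show that
$$
\sum_{q\mid[v_1,v]}\beta_1(v_1)\beta_2(v)\sum_pk_p(v_1,v)\ll P_i^{1/2}N^2/q .
$$
By Cauchy's inequality it is enough to bound
$$
\sum_\Lambda\ \sum_{v\in\Lambda,\ |v|^2\le N}\Bigl|\sum_{v_1\in\Lambda}\sum_p\beta_1(v_1)k_p(v_1,v)\Bigr|^2
$$
by $O(P_iq\nu^3)$, where $\Lambda$ runs through the $q$-lattices. Expand the square, and count the vectors $v$ in each sublattice by area. The main terms cancel for $p\ne p'$. For $p=p'$ they contribute $O(P_iq\nu^3)$, because $O(N^2/qp^3)$ primitive pairs $v_1,v_1'$ share a $qp^3$-lattice.

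The errors total $O(P_i^8\nu^2\sum_\Lambda\sqrt N/l_\Lambda)$, where $l_\Lambda\ll\sqrt q$ is the minimum of $\Lambda$. A vector of content $t$ lies in $O(\gcd(t,q))$ of the lattices. Hence
$$
\sum_\Lambda 1/l_\Lambda\ll\sqrt q\sum_t\gcd(t,q)t^{-2}\ll\sqrt q .
$$
The errors are thus $O(P_i^8q\nu^{5/2})$, which is enough.
\end{proof}

\subsection{Removing $\alpha$.}\label{first}
Reserve two indices with $\sigma_i=\sigma$. Every multiple of $\sigma2^{-J}$ in $[J\sigma,(J^2+J-1)\sigma)$ is a sum of some of the other $\sigma_i$. Indeed, we may take either $\sigma_j$ or $\sigma_{J+j}$ for each $j\le J$, and add further copies of $\sigma$. So we can split the prime variables to write $y=y_0y_1$, with $y_0\asymp Y_0$, $y_1\asymp Y$, $Y_0Y=X^{1/6}$, in such a way that the reserved primes divide $y_0$ and
$$
E\le d:=NY/\sqrt X\le E^2 .
$$
Put $n=N/Y_0^3=dY^2$. As $J$ is large, $n\ge P^{100}$.

Let $W\ge0$ be a Lipschitz function that equals $1$ on $[0,1]$ and vanishes beyond $2$. By Cauchy's inequality in $(y_0,w)$ it suffices to prove
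\begin{equation}\label{e1}
\sum_{y_0}\sum_\Lambda\sum_{w\in\Lambda}W(|w|^2/M)\Bigl|\sum_{y_1}\ \sum_{v\in\Lambda,\ [v,w]=y_0^3y_1^3}\beta(v)\Bigr|^2\ll Y_0Y^2NL^{-B}
\end{equation}
for every $B$, where $\Lambda$ runs through the $y_0^3$-lattices.

Expand the square with variables $y_1,v_1$ and $y_2,v_2$, and put $[v_1,v_2]=y_0^3\Delta$. If $\Delta=0$ then $v_1=v_2$ and $y_1=y_2$. By Lemma \ref{orb} these terms contribute $O(Y_0Y\sqrt X)=O(Y_0Y^2N/d)$. Otherwise $\Delta w=y_1^3v_2-y_2^3v_1$. This $w$ is integral, and then lies in $\Lambda$, exactly when $\rho=v_2/v_1$ satisfies
\begin{equation}\label{e2}
y_1^3\rho\equiv y_2^3\pmod\Delta .
\end{equation}
Given $y_0,y_1,y_2,\Delta$, there are at most $y_0^3\gcd(y_1^3,\Delta)$ such classes $\rho$. Each determines the orbit of $(v_1,v_2,w)$, and so gives $O(1)$ terms, by Lemma \ref{orb} applied to $(v_1,w)$. Hence, for given $y_0,y_1,y_2$, there are $O(R)$ terms with $0<|[v_1,v_2]|\le R$ and $|w|^2\ll M$.

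Let $H=\lceil L^B\rceil$. Cut the plane of $v$ into squares of side $\sqrt NH^{-3}$, and cut the interval defining each $\cP_i$ into $H^3$ equal parts. This divides the tuples $(y_0,y_1,y_2,v_1,v_2)$ into $L^{O(1)}$ cells. Discard the cells on which $|[v_1,v_2]|\le N/H$ somewhere. Discard also those in which $y_1$ and $y_2$ take a prime from the same part. On any other cell meeting $|w|^2\le2M$, the vector $w$ varies by $O(\sqrt MH^{-2})$, and we replace $W$ by a constant there. By the count just made, these steps cost $O(Y_0Y^2N/H)$.

Now fix a cell. On it $y_0,y_1,y_2$ run through product sets, and $\gcd(y_1,y_2)=1$. By symmetry we may assume $\Delta>0$, so that $n/H\ll\Delta\ll n$. Let $\beta_1,\beta_2$ be the restrictions of $\beta,\bar\beta$ to the two squares. Given functions $\theta_\Delta$ on $\Z/\Delta$ that vanish off the units, for $\Delta$ in this range, define
$$
\cC(\theta)=\sum_{y_0}\sum_\Delta\ \sum_{[v_1,v_2]=y_0^3\Delta}\beta_1(v_1)\beta_2(v_2)\theta_\Delta(v_2/v_1).
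$$
Lemma \ref{orb} gives
\begin{equation}\label{triv}
\cC(\theta)\ll Y_0N\sum_\Delta\max|\theta_\Delta| .
\end{equation}
Let $\Theta_\Delta(\rho)$ be $d$ times the number of solutions $y_1,y_2$ of \eqref{e2}. It remains to prove, for every $B'$, that
\begin{equation}\label{goal}
\cC(\Theta)\ll Y_0nNL^{-B'}.
\end{equation}

A solution of \eqref{e2} is prime to $\Delta$, and has $y_2\equiv\kappa y_1$ for one of the $O(X^\e)$ cube roots $\kappa$ of $\rho$. It is thus a primitive vector of length $O(Y)$ in a lattice of covolume $\Delta\gg Y^2$. Consequently
\begin{equation}\label{sup}
\Theta_\Delta(\rho)\ll dX^\e .
\end{equation}

\subsection{Dilating the residue class.}\label{dil}
Write $\theta_\Delta=\sum_\chi\hat\theta_\Delta(\chi)\chi$, the sum being over the Dirichlet characters modulo $\Delta$.

\begin{lem}\label{key}
There is an absolute constant $C_0$ with the following property. Suppose that $G\ge E$, $G^{C_0A^2}\le P$ and $|\theta_\Delta|\le1$, and that one of the following holds.

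(a) For all $\Delta$ and $\chi$ we have $|\hat\theta_\Delta(\chi)|\le G^{-C_0A^2}$.

(b) There is a primitive character $\psi_0$ such that each non-zero $\theta_\Delta$ is a multiple of a character of conductor at least $G^{C_0A^2}$ whose cube is induced by $\psi_0$.

\noindent Then $\cC(\theta)\ll Y_0nNG^{-1/9}$.
\end{lem}

\begin{proof}
Write $y_0=urs$, where $r,s\asymp P$ are the reserved primes. Fix $u$, and put $q=u^3$ and $\mathcal U=NP^4n^2$. We apply Cauchy's inequality in $v_2$, which we rename $v$. It then suffices to show that
\begin{equation}\label{e3}
\sum_\Lambda\sum_{v\in\Lambda}W(|v|^2/N)\Bigl|\sum_{r,s,\Delta}\ \sum_{\substack{v_1\in\Lambda\\ [v_1,v]=qr^3s^3\Delta}}\beta_1(v_1)\theta_\Delta(v/v_1)\Bigr|^2\ll\mathcal UX^\e G^{-1/4},
\end{equation}
where $\Lambda$ runs through the $q$-lattices. In this proof the exponent in $G^{O(1)}$ is always absolute.
\smallskip

{\it Step 1: Expanding the square.} Put $b_i=r_i^3s_i^3\Delta_i$ and $e_i=v/v_i$ for $i=1,2$. Put $[v_1,v_2]=qD$, so that $|D|\le N/q\asymp P^6n$. The terms with $D=0$ contribute $O(NP^2n)$. Otherwise $Dv=b_1v_2-b_2v_1$. With $\rho=v_2/v_1$, the vector $v$ is integral exactly when $b_1\rho\equiv b_2\pmod D$. Moving $v_1$, respectively $v_2$, to $(1,0)$ we then find
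\begin{equation}\label{e4}
De_1\equiv b_1\rho-b_2\pmod{D\Delta_1},\qquad De_2\equiv b_1-b_2\bar\rho\pmod{D\Delta_2},
\end{equation}
where $\bar\rho$ is an inverse modulo $D$.

As in section \ref{first}, for given $r_i,s_i,\Delta_i,D$ there are $O(qH\gcd(b_1,D))$ terms. We form cells again, now cutting the ranges of $r_i$, $s_i$, $\Delta_i$ and of the coordinates of $v_i$ into pieces of lengths $PG^{-3}$, $PG^{-3}$, $nG^{-3}$ and $\sqrt NG^{-3}$. At a cost $O(\mathcal UX^\e/G)$ we may assume that $q|D|\ge N/G$ and that $W$ is constant on each of the $G^{O(1)}$ cells.
\smallskip

{\it Step 2: Common factors.} Call a term degenerate if $r_1=r_2$, or $s_1=s_2$, or some $r_i$ or $s_i$ divides $\Delta_1\Delta_2$. Such terms contribute $O(\mathcal UX^\e/P)$. Consider any other non-zero term, so that $e_i$ is prime to $\Delta_i$. By \eqref{e4}, the $r_i$ and $s_i$ are prime to $D$, and a prime dividing two of $D,\Delta_1,\Delta_2$ divides all three. Write
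$$
|D|=g_0m_0,\qquad\Delta_1=g_1m_1,\qquad\Delta_2=g_2m_2,
$$
where the $g_i$ contain the full powers of $3$ and of these common primes. The terms with $g:=g_0g_1g_2>G$ contribute
$$
\ll\mathcal UH\sum_{g>G}\frac{\gcd(g_0,g_1)}{g_0g_1g_2}\le\mathcal UHG^{-1/4}\sum(g_0g_1)^{-1/4}g_2^{-3/4}\ll\mathcal UHG^{-1/4},
$$
since the last sum has Euler factors $1+O(p^{-5/4})$.

Fix a cell and $g_0,g_1,g_2$ with $g\le G$. Fix also the classes of all $r_i,s_i,m_i$ modulo $3g$, and the class of $\rho$ modulo $g_0$. There are $G^{O(1)}$ choices. By \eqref{e4}, $e_i$ is now fixed modulo $g_i$, while $e_1\equiv-b_2\bar D\pmod{m_1}$ and $e_2\equiv b_1\bar D\pmod{m_2}$. Put $c_i=s_i^3m_i$. Then
$$
\theta_{\Delta_1}(e_1)=\vartheta_{m_1}(r_2^3c_2\bar m_0),\qquad\theta_{\Delta_2}(e_2)=\vartheta'_{m_2}(r_1^3c_1\bar m_0),
$$
for functions $\vartheta_m,\vartheta'_m$ on $\Z/m$ that are bounded by $1$ and vanish off the units. In case (a) their Fourier coefficients are at most $\zeta:=G^{1-C_0A^2}$. In case (b) the conductor of $\psi_0$ divides $g_1$ and $g_2$. So in that case they are multiples of cubic characters of conductor at least $1/\zeta$.

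By Lemma \ref{orb}, $O(qG^2)$ pairs $v_1,v_2$ have a given $m_0$ and a given $\rho$ modulo $m_0$. After rescaling $\rho$ by a unit, our part of \eqref{e3} is therefore
$$
\ll qG^2\sum_{r_1,r_2,m_0}\ \sum_{\rho\in(\Z/m_0)^\times}|T|+\mathcal UG^3/P,
$$
where
$$
T=\sum_{c_1\rho\equiv c_2\ (m_0)}\vartheta_{m_1}(r_2^3c_2\bar m_0)\overline{\vartheta'_{m_2}(r_1^3c_1\bar m_0)} .
$$
A sum over $c_i$ means a sum over $s_i$ and $m_i$, both prime to $m_0$. The term $\mathcal UG^3/P$ allows us to give the degenerate summands of $T$ any bounded values. The variables satisfy
$$
nG^{-2}\ll m_1,m_2\ll n,\qquad P^6nG^{-2}\ll m_0\ll P^6n .
$$
Put $V=\sum_{r_1,r_2,m_0,\rho}|T|^2$. By Cauchy's inequality it suffices to prove
\begin{equation}\label{e5}
V\ll P^6n^4G^{-C_1}
\end{equation}
for a suitable absolute $C_1$. Let $Q=G^{C_2}$. We take $C_2$ large in terms of $C_1$, and then $C_0$ large in terms of $C_2$.
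\smallskip

{\it Step 3: Case (a).} Expanding $V$ gives $V\ll P\sum|\Phi|$. Here the sum is over the solutions of $c_1c_2'-c_2c_1'=m_0h$, in which $|h|\ll nG^2$, and
$$
\Phi=\sum_{r}\vartheta_{m_1}(r^3c_2\bar m_0)\overline{\vartheta_{m_1'}(r^3c_2'\bar m_0)} .
$$
By the divisor bound there are $O(P^8n^3X^\e)$ solutions with $h=0$, and $O(P^4n^4X^\e)$ in all. We claim that $O(P^4n^4X^\e G^2Q^{-1/4})$ solutions have
$$
|h|\le n/Q\qquad\mbox{or}\qquad\gcd(c_1c_2',c_2c_1')>Q .
$$
Indeed, the first condition confines $m_2'$ to an interval of length $O(nG^2/Q)$ once $c_1,c_1',c_2,s_2'$ are given. The second forces two of the four numbers to have a common factor above $Q^{1/4}$. The bound $\Phi\ll P$ suffices for these solutions.

Among the remaining solutions, $O(P^2nQ^2)$ have given $c_1,c_1',h$. For once $c_2$ and $s_2'$ are chosen, $m_2'$ is determined modulo $|h|/\gcd(h,c_1s_2'^3)\ge n/Q^2$. Write $c_1=s^3m$ and $c_1'=s'^3m'$. The equation shows that $c_2\bar m_0\equiv t\bar s'^3\pmod m$ and $c_2'\bar m_0\equiv t'\bar s^3\pmod{m'}$, where
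\begin{equation}\label{e6}
tm'\equiv-h\pmod m,\qquad t'm\equiv h\pmod{m'} .
\end{equation}
These conditions do not involve $s$ or $s'$. By positivity, the remaining solutions satisfy
$$
\sum|\Phi|^2\ll P^2nQ^2\sum_{m,m',h,t,t'}\ \sum_{s\nmid m',\ s'\nmid m}\Bigl|\sum_r\vartheta_m(r^3\bar s'^3t)\overline{\vartheta_{m'}(r^3\bar s^3t')}\Bigr|^2,
$$
where the outer sum is subject to \eqref{e6} and $\gcd(m,m')\le Q$. Put
$$
\Psi_m(t;r,r')=\sum_{s\nmid m}\vartheta_m(r^3\bar s^3t)\overline{\vartheta_m(r'^3\bar s^3t)} .
$$
The sum over $s,s'$ equals $\sum_{r,r'}\Psi_m(t;r,r')\overline{\Psi_{m'}(t';r,r')}$. Given $m,m',t$ there are $O(G^4Q)$ pairs $h,t'$, and symmetrically. Hence
\begin{equation}\label{e7}
\sum|\Phi|^2\ll P^6n^4Q^3G^4\eta,\qquad\eta:=\max_m\frac1{P^4\varphi(m)}\sum_{t,r,r'}|\Psi_m(t;r,r')|^2 .
\end{equation}

The quantity $\eta$ involves only one modulus at a time. For $r,r'\nmid m$ let $w(t)=\vartheta_m(r^3t)\overline{\vartheta_m(r'^3t)}$. The mean square of $\Psi_m$ over $t$ is $\sum_\psi|\hat w(\psi)|^2|\sum_s\psi^3(s)|^2$. By Lemma \ref{chars} with $Z=Q^2$, all but $O(Q^{2A})$ characters $\psi$ together contribute $O(P^2Q^{-4})$. The excepted characters do not depend on $r,r'$. For each of them,
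$$
\hat w(\psi)=\sum_\chi a_\chi\bar\chi^3(r'),\qquad a_\chi=\hat\vartheta_m(\chi\psi)\overline{\hat\vartheta_m(\chi)}\,(\chi\psi)^3(r).
$$
Here $\sum|a_\chi|\le1$ and $|a_\chi|\le\zeta^2$. Lemma \ref{chars} with $Z=Q^{2A+4}$ gives
$$
\sum_{r'}|\hat w(\psi)|^2\le\sum_{\chi,\chi'}|a_\chi a_{\chi'}|\Bigl|\sum_{r'}(\chi'\bar\chi)^3(r')\Bigr|\ll P(Z^{-1}+Z^A\zeta^2)\ll P/Z .
$$
So $\eta\ll Q^{-4}$. By \eqref{e7} and Cauchy's inequality, $V\ll P^6n^4X^\e G^2Q^{-1/4}$. This proves \eqref{e5}.
\smallskip

{\it Step 4: Case (b).} Let $\chi_m,\chi'_m$ be the cubic characters in $\vartheta_m,\vartheta'_m$. We choose the degenerate summands so that the cubes drop out of their arguments. Orthogonality modulo $m_0$ then gives
$$
V\ll P^4\sum_{m_0}\frac1{\varphi(m_0)}\sum_{\psi\bmod m_0}\Bigl|\sum_{s_1}\psi^3(s_1)\Bigr|^2|R_\psi|^2,
$$
where
$$
R_\psi=\sum_{m_1,m_2}a(m_1)a'(m_2)\psi(m_1)\bar\psi(m_2)\chi_{m_1}(m_2)\overline{\chi'_{m_2}(m_1)}
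$$
and $a,a'$ are bounded coefficients depending on $m_0$. The sum of $|R_\psi|^2/\varphi(m_0)$ over $m_0$ and $\psi$ is at most the number of solutions of $m_1m_2'\equiv m_2m_1'\pmod{m_0}$, which is $O(n^4X^\e)$. So Lemma \ref{chars} gives
$$
V\ll P^6X^\e\bigl(n^4Q^{-2}+Q^A\max|R_\psi|^2\bigr).
$$
It remains to show that $R_\psi\ll n^2X^\e\zeta^{1/3}$.

The two characters are induced by cubic residue symbols $(\cdot/\pi_1)$ and $(\cdot/\pi_2)$. Here $\pi_i\equiv1\pod3$ is an Eisenstein integer of squarefree norm $f_i\ge1/\zeta$, and $m_i=f_ik_i$. Fix $k_1,k_2$, and put $M_i=n/k_i\gg1/\zeta$. For coprime $f_1,f_2$, cubic reciprocity gives
$$
(f_2/\pi_1)\overline{(f_1/\pi_2)}=(\bar\pi_2/\pi_1)(\pi_1/\bar\pi_2)=\overline{(\pi_1/\bar\pi_2)} .
$$
All other factors depend on only one of $\pi_1,\pi_2$. By the cubic large sieve (\cite{hb2}, Theorem 2), the matrix of the cubic symbol on squarefree elements $\equiv1\pod3$ of norms $O(M_1)$, $O(M_2)$ has operator norm
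$$
\ll X^\e\bigl(M_1+M_2+(M_1M_2)^{2/3}\bigr)^{1/2}.
$$
For bounded coefficients this gives $O(X^\e M_1M_2\min(M_1,M_2)^{-1/3})$. The condition $\gcd(\pi_1,\pi_2)=1$ is removed by M\"obius inversion; a common factor of norm $j$ multiplies the bound by $j^{-5/3}$, which is summable. Summing over $k_1,k_2$ finishes the proof.
\end{proof}

\subsection{End of proof of Proposition \ref{p1}.}\label{end}
We have
$$
\hat\Theta_\Delta(\chi)=\frac n{\varphi(\Delta)}\gamma(\chi),\qquad\gamma(\chi)=Y^{-2}\sum_{y_1}\chi^3(y_1)\sum_{y_2}\bar\chi^3(y_2)\ll1 .
$$
Put
$$
Z=E^{36C_0A^2},\qquad F=Z^AE^5,\qquad F'=F^{27C_0A^2}.
$$
Since $A$ has order $J^2$ and $P=E^{2^J}$, we have $F'\le P^{1/100}$ for large $J$. Split $\Theta=\Theta^0+\Theta^1+\Theta^2$ as follows. The characters of conductor at most $F'$ go into $\Theta^0$. The other characters whose cube has conductor at most $F$ go into $\Theta^1$. The rest go into $\Theta^2$.

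As $F'^2\le Y$, the large sieve shows that $\sum|\gamma(\chi)|\ll X^\e$, the sum being over the $\chi$ modulo $\Delta$ whose cube has conductor at most $F'$. Thus $\Theta^0,\Theta^1\ll X^\e$, and $|\Theta^2|\le E^3$ by \eqref{sup}.

Apply the first part of Lemma \ref{chars} to one of the prime variables in $y_1$. There are $O(nZ^A/F)=O(nE^{-5})$ moduli $\Delta$ divisible by the conductor of an excepted character whose conductor exceeds $F$. We treat these by \eqref{triv}. For all other $\Delta$, the function $E^{-3}\Theta^2$ satisfies (a) of Lemma \ref{key} with $G=E^{36}$. Next, $\Theta^1$ is a linear combination, with total weight $O(F^2X^\e)$, of functions satisfying (b) with $G=F^{27}$. Therefore
$$
\cC(\Theta^1)+\cC(\Theta^2)\ll Y_0nN/E .
$$

In $\Theta^0$ we replace each $\chi$ by its primitive character, which changes $\gamma(\chi)$ by $O(1/P)$. We also write $\Delta/\varphi(\Delta)=\sum_{k\mid\Delta}\mu^2(k)/\varphi(k)$ and omit the terms with $k>E$. By \eqref{triv} this costs $O(Y_0nNX^\e/E)$. Write $D=[v_1,v_2]$. Since $y_0$ has no prime factor below $F'$, what remains is
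$$
n\sum_{k\le E}\frac{\mu^2(k)}{\varphi(k)}\sum_{f\le F'}\ \sideset{}{^*}\sum_{\chi\bmod f}\gamma(\chi)\sum_{k\mid D,\ f\mid D}\frac{\beta_1(v_1)\beta_2(v_2)\chi(v_2/v_1)}D\sum_{y_0^3\mid D}y_0^3 ,
$$
where the star denotes primitive characters. On our cell $D$ is constant up to a factor $1+O(H^{-2})$. Expanding in a geometric series, we write $1/D$ as a combination, with total weight $O(H/N)$, of products of bounded functions of $v_1$ and of $v_2$. Fix $v_1,v_2$ modulo $kf$ and apply Lemma \ref{peel}. This replaces the innermost sum by a constant $O(Y_0)$, at a total cost $O(Y_0nNHF'^{11}P^{-1/2})$. So \eqref{goal} will follow from
\begin{equation}\label{e8}
\sum_{k\le E}\frac1{\varphi(k)}\sum_{f\le F'}\ \sideset{}{^*}\sum_{\chi\bmod f}\Bigl|\sum_{k\mid D,\ f\mid D}\frac{\beta_1(v_1)\beta_2(v_2)\chi(v_2/v_1)}D\Bigr|\ll NL^{-B'}.
\end{equation}

First let $f>L^{B_1}$. Separate $1/D$ as before, and detect $k\mid D$ by putting $v_1,v_2$ in a common $k$-lattice. Let $\tilde\beta_i$ be the resulting coefficients, and put $S_i(\xi)=\sum_v\tilde\beta_i(v)e(\xi\cdot v)$. We have
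$$
1_{f\mid D}\,\chi(v_2/v_1)=f^{-2}\sum_{h\in(\Z/f)^2}\ \sum_{t\bmod f}\chi(t)\,e\bigl(h\cdot(v_2-tv_1)/f\bigr).
$$
As $\chi$ is primitive, only vectors $h$ of exact order $f$ contribute. Group these into orbits under $(\Z/f)^\times$. Cauchy's inequality and orthogonality of the $\chi$ then bound the sum over $\chi$ by
$$
f^{-1}\prod_{i=1,2}\Bigl(\sum_h|S_i(h/f)|^2\Bigr)^{1/2}.
$$
For $R<f\le2R$ the points $h/f$ are $(2R)^{-2}$-spaced, and $R^4\le N$. By the two-dimensional large sieve these $f$ contribute $O(R^{-1}N\|\tilde\beta_1\|_2\|\tilde\beta_2\|_2)$. Summing over the $k$-lattices, $k$ and $R$, we get $O(HNL^{1-B_1})$ in \eqref{e8}.

Now let $f\le L^{B_1}$. By Lemma \ref{orb}, $O(N^2/k)$ pairs have $k\mid D$. So the terms with $k>L^{3B_1}$ contribute $O(HNL^{-B_1})$. In the remaining terms we fix $v_2$ and sum over $v_1$ in residue classes modulo $kf\le L^{4B_1}$. Since $\beta$ is balanced, partial summation saves any power of $L$. Taking $B_1$ large proves \eqref{e8}, and with it Proposition \ref{p1}.\qed

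\section{Proof of Theorem \ref{t1}.}\label{main}

We keep $\delta$, $J$, $\cY$ and the sign from section \ref{det}. We first determine the level of distribution of our sequence, then translate Proposition \ref{p1} to ideals, and finally apply Buchstab's identity.

The field $\Q(\sqrt{\pm3})$ has class number $1$. Its units map onto the units modulo $3$, so every ideal prime to $3$ has a generator $\equiv1\pmod3$. We call such elements primary. For $y\in\cY$, the primary elements of trace $32y^3$ are exactly the
$$
z=16y^3+3x\sqrt{\pm3},\qquad x\in\Z,
$$
and $\Nm z=256y^6\mp27x^2$. Let $a_0(\fz)$ be the number of these $z$ with $y\in\cY$, $x$ odd, $X<\Nm z\le2X$ and $(z)=\fz$. By our choice of the $\cP_i$, we have $256y^6\ge4X$ for the upper sign and $256y^6\le X/4$ for the lower sign. The density of the norms is the monotone function
$$
\omega(t)=\sum_{y\in\cY}\bigl(108\,|t-256y^6|\bigr)^{-1/2}\qquad(X<t\le2X),
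$$
which we extend by zero. Its integral is $\cA\asymp X^{2/3}L^{-J^2-2J}$.

Call an ideal primitive if it is prime to $6$ and has no rational prime factor. A rational prime dividing one of our $z$ divides both $x$ and $y$. So imprimitive ideals have total weight $O(X^{2/3}/P)$, which is always negligible.

\subsection{Level of distribution.}
The next lemma follows the method of \cite{foi}. In it $I$ runs through intervals.

\begin{lem}\label{ti}
We have
$$
\sum_{\substack{\fd\ \mathrm{primitive}\\ \Nm\fd\le X^{2/3-\delta/2}}}\max_I\Bigl|\sum_{\fd\mid\fz,\ \Nm\fz\in I}a_0(\fz)-\frac1{\Nm\fd}\int_I\omega\Bigr|\ll X^{2/3-\delta/100}.
$$
\end{lem}

\begin{proof}
Let $\eta=\delta/50$. We bound $1_I$ above and below by smooth functions $\phi$ with $\phi^{(j)}\ll_j X^{-j(1-\eta)}$, taken from a fixed family of $O(X^{2\eta})$ functions. This changes the main terms by $O(X^{2/3-\eta}L)$ in total.

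We count all $x$ and subtract the even $x$, which are treated in the same way. If $\Nm\fd=m$, then $\fd\mid z$ means $x\equiv\nu y^3\pmod m$. Here $\nu$ is a root of $27\nu^2\mp256$ modulo $m$, and it determines $\fd$. Poisson summation gives the main term and the remainder
$$
\frac1m\sum_{h\ne0}\sum_{y\in\cY}\frac{e(hy^3\nu/m)}{|h|}\int\phi\bigl(256y^6\mp27u^2/h^2\bigr)e(-u/m)\,du .
$$
Take $m\asymp R$ and $|h|\asymp H$. We may assume $H\le RX^{-1/2+2\eta}$, and we have $u\ll H\sqrt X$. For a fixed irreducible quadratic polynomial, the large sieve for its roots \cite{bbdt} states that
$$
\sum_{m\asymp R}\sum_\nu\Bigl|\sum_{j\le T}c_je(j\nu/m)\Bigr|^2\ll(R+T)\sum|c_j|^2 .
$$
Apply this for each $u$, with $j=|h|y^3$. The remainders then sum to
$$
\ll X^{1/2+\e}R^{-1/2}(R+H\sqrt X)^{1/2}(HX^{1/6})^{1/2}\ll X^{2/3-\delta/4+2\eta+\e}.
$$
Summing over the functions $\phi$ gives the lemma.
\end{proof}

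Call an ideal rough if its norm has no prime factor below $\exp(\sqrt L)$. On rough ideals put $a(\fz)=a_0(\fz)$ and $b(\fz)=c\,\omega(\Nm\fz)$, and let both vanish elsewhere. We apply the fundamental lemma of the sieve (\cite{ik}, Lemma 6.3) to both sequences, with level $X^{\delta/3}$. For $a_0$, a prime $p>3$ divides the norm with density $2/p$ if it splits, and with density $0$ otherwise. We choose $c=c(X)$ so that the two main terms agree; it lies between absolute positive constants. Lemma \ref{ti} then gives
\begin{equation}\label{I}
\sum_{\Nm\fd\ll X^{2/3-\delta}}\max_I\Bigl|\sum_{\fd\mid\fz,\ \Nm\fz\in I}(a-b)(\fz)\Bigr|\ll X^{2/3}\exp(-L^{1/3}).
\end{equation}
Imprimitive rough $\fd$ are included here, since for them $\sum1/\Nm\fd\ll L\exp(-\sqrt L)$.

\subsection{Bilinear sums.}
Consider the Hecke characters given on primary elements by $\xi((v))=\chi(v)\xi_\infty(v)$, with $\chi$ a character modulo $3q$. For the lower sign, $\xi_\infty(v)=(v/|v|)^\tau$. For the upper sign, $\xi_\infty(v)$ is $|v/\bar v|^{i\tau}$ times a character of the signs of $v$ and its conjugate $\bar v$. Call a bounded function $\beta$ on rough ideals {\it regular} if, for every $B$,
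$$
\sum_{\Nm\fv\le t}\beta(\fv)\xi(\fv)\ll t\exp(-L^{1/5})\qquad(t\le X)
$$
for all non-trivial $\xi$ with $q,|\tau|\le L^B$.

For such $\xi$ and for $t\ge\exp(\sqrt L)$, the Siegel--Walfisz theorem for Hecke characters (\cite{mit}; cf.\ \cite{ik}, Chapter 5) bounds $\sum_{\Nm\q\le t}\xi(\q)$, taken over primes, by $O(t\exp(-c_BL^{1/4}))$. Hence $\beta$ is regular if it is a signed sum of products $\fd\q$ in which, for each $\fd$, the prime $\q$ runs through an interval of norms. In particular this holds for the indicator of the rough ideals with no prime factor of norm below a given bound, as one sees by taking for $\q$ the largest prime factor.

\begin{lem}\label{tii}
Let $\alpha,\beta$ be bounded functions on rough ideals. Suppose that $\beta$ is regular and supported on $X^{1/3+\delta}\ll\Nm\fv\ll X^{1/2-\delta}$. Then for every $B$
$$
\sum_{\fv,\fw}\beta(\fv)\alpha(\fw)(a-b)(\fv\fw)\ll X^{2/3}L^{-B}.
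$$
\end{lem}

\begin{proof}
Cut the range of $\Nm\fv$ into intervals whose endpoints have ratio $1+\exp(-L^{1/6})$. On the rough ideals of each interval, subtract from $\beta$ its mean value there. The subtracted part is covered by \eqref{I} with $\fd=\fw$. The difference $\beta'$ satisfies
\begin{equation}\label{e9}
\sum_{\Nm\fv\le t}\beta'(\fv)\xi(\fv)\ll tL^{-B}
\end{equation}
for every $B$ and all the $\xi$ above, now including the trivial one. Its contribution to the sum with $b$ is negligible by partial summation.

In the sum with $a$ we may restrict to primitive $\fv,\fw$. Let $v$ be the primary generator of $\fv$. For the upper sign we make it unique by taking it in a fundamental domain for the primary units that is a finite union of cones. Put $w=z/v$. Then $w$ is primary, and the conjugates of $v$ and $w$ have sizes $\sqrt{\Nm\fv}$ and $\sqrt{\Nm\fw}$.

Cut the signed norms of $v$ and $w$ into intervals with ratio $1+L^{-B_1}$. By Lemma \ref{ti}, the pairs of intervals on which $\Nm(vw)$ crosses $X$ or $2X$ contribute $O(\cA L^{1-B_1})$. On the other pairs the only condition linking $v$ and $w$ is that $vw$ has trace $32y^3$. In an integral basis this reads
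$$
[\bar v,\sqrt{\pm3}\,w]=c_0y^3,
$$
with $c_0=16$ for the upper sign and $c_0=32$ for the lower sign. Both vectors are primitive, so they lie in a common $c_0$-lattice. In a basis of that lattice their determinant is $y^3$.

It remains to see that the coefficient of $\bar v$ is balanced. Up to an error $O(L^{-B})$ in the mean, the indicator of a residue class and a convex set in the fundamental domain is a combination of $L^{O(1)}$ products of a character $\xi$ and the indicator of an interval of norms. So balancedness follows from \eqref{e9}, and Proposition \ref{p1} applies.
\end{proof}

\subsection{The sieve.}
Order the prime ideals by norm, breaking ties in any way. Let $S(\fd,\q)$ be the sum of $(a-b)(\fd\fw)$ over the $\fw$ all of whose prime factors are $\ge\q$. For a real number $t$ define $S(\fd,t)$ in the same way, using norms. Up to a negligible error, the sum of $a-b$ over prime ideals is $S(1,\sqrt{2X})$. With $t=X^{1/6-2\delta}$, Buchstab's identity gives
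\begin{align*}
S(1,\sqrt{2X})={}&S(1,t)-\sum_{t\le\Nm\p<X^{1/3-\delta}}S(\p,t)-\sum_{X^{1/3-\delta}\le\Nm\p<\sqrt{2X}}S(\p,\p)\\
&+\sum_{\substack{\q<\p\\ t\le\Nm\q,\ \Nm\p<X^{1/3-\delta}}}S(\p\q,\q).
\end{align*}

In the last two sums, first consider the terms in which $\fd=\p$, respectively $\fd=\p\q$, has $\log\Nm\fd/L$ in
$$
[\tfrac13-4\delta,\tfrac13+\delta]\cup[\tfrac12-\delta,\tfrac12+2\delta].
$$
Sift the norms by the primes below $X^{1/20}$, using Selberg's upper bound and Lemma \ref{ti}. These terms contribute $\ll\cA L^{-1}\sum1/\Nm\fd\ll\delta\cA/L$. For large $X$ the constant here is absolute. We claim that everything else is $o(\cA/L)$.

In the remaining $S(\p,\p)$ we have $X^{1/3+\delta}<\Nm\p<X^{1/2-\delta}$. The condition on $\fw$ then says just that $\fw$ is prime, so Lemma \ref{tii} applies.

To $S(1,t)$ and $S(\p,t)$ we apply Buchstab's identity repeatedly, stopping when the product $\fd$ of the extracted primes first has norm at least $X^{1/3+\delta}$. This produces terms $\pm S(\fd,1)$ with $\Nm\fd<X^{1/3+\delta}$, each $\fd$ occurring at most once, and these are covered by \eqref{I}. It also produces terms $\pm S(\fd,\q)$, where $\q$ is the least prime factor of $\fd$, $\Nm\q<t$, and $X^{1/3+\delta}\le\Nm\fd\le X^{1/2-\delta}$.

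In these terms, and in the remaining $S(\p\q,\q)$, cut the range of $\Nm\q$ into intervals with ratio $1+L^{-4}$. Replace the lower bound $\q$ for the prime factors of $\fw$ by the lower end of the interval. This affects only terms in which $\fw$ has a prime factor $\q'$ in the same interval. We bound these by Lemma \ref{ti} and its trivial analogue for $b$. The modulus is $\fd\q'$ in the first case. In the second it is $\q\q'$, and each $\fz$ allows $O(1)$ choices of $\p$. Both moduli have norm $O(X^{2/3-2\delta})$, and $\sum1/\Nm\q'\ll L^{-4}$ on each interval. So the total change is $O(\cA L^{-3})$.

The variables are now separated, and Lemma \ref{tii} applies on each interval. When $\Nm\fd\le X^{1/2-\delta}$ we take $\fv=\fd$, whose coefficient is regular because of the variable $\q$. When $\fd=\p\q$ has norm between $X^{1/2+2\delta}$ and $X^{2/3-2\delta}$, we take for $\fv$ the cofactor. This proves the claim.

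\subsection{End of proof.}
By the prime ideal theorem $\sum_\p b(\p)\gg\cA/L$, with an absolute constant. Fix $\delta$ small enough, and then $J$. We obtain $\sum_\p a(\p)\gg\cA/L$. Each prime ideal has weight $O(1)$, since the conjugates of its generators $z$ have size $\sqrt X$. Hence, for either sign, there are $\gg X^{2/3}L^{-(J+1)^2}$ primes
$$
\ell=256y^6\mp27x^2\in(X,2X],\qquad y\asymp X^{1/6}.
$$

Lemma \ref{s4} applies to these primes and gives part (a). By Tate's theorem, the projective representation defined by $K$ has an odd linear lift unramified outside $\ell\cdot\infty$. This lift comes from a newform of weight $1$ by \cite{lan}, \cite{tun}. If $\ell\equiv5\pod8$, the decomposition group at $\ell$ is cyclic. We can then choose the lift to be $\alpha\oplus1$ on $I_\ell$, with $\alpha$ of order $4$. Its conductor is $\ell$, which gives part (c).

Finally, apply Theorem 1(b) of \cite{kv} with $N=1$. It gives mod $\lambda$ eigenforms of level $1$ with projective kernel field $K$. Their weights are $(\ell+3)/4$ and $(3\ell+1)/4$ if $K$ is locally cyclic with ramification index $4$ at $\ell$. They are $(\ell+5)/4$ and $(3\ell+7)/4$ if $K$ is locally dihedral of degree $8$. The eigenvalues lift to characteristic $0$ by the Deligne--Serre lemma, and part (b) follows.\qed

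\section{Additional remarks.}

\subsection{}
The three families are specializations of covers of the projective line with one rational branch point and two conjugate ones. The inertia groups have orders $(3;4,4)$ for $S_4$, $(2;5,5)$ for $A_5$, and $(2;6,6)$ for $S_5$. The specialization meets the conjugate pair only at $\ell$, apart from the primes of bad reduction. Its denominator is essentially $y^3$ or $y^2$, and so meeting the rational branch point causes no ramification.

\subsection{}
Two cases in level $1$ remain open: type $A_5$, and type $S_4$ in the weights $(\ell+1)/2$ and $(\ell+3)/2$. In both, the inertia group at $\ell$ has order $2$. Two involutions generate a dihedral group, so no cover of the above shape can produce these fields.

\end{document}
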